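\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\ep}{\varepsilon}
\newcommand{\h}{\mathcal{H}_{\infty}}
\newcommand{\modo}{\mathrm{Mod}_{1}}
\newcommand{\capo}{\mathrm{cap}_{1}}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\bx}{box}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dive}{div}

\begin{document}
\title[A boxing inequality for two plates]{A boxing inequality for condensers with two arbitrary plates}
\author{Claude}
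\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute, up to a multiplicative constant, the $1$-modulus of the curves joining two arbitrary disjoint compact sets in $\R^n$ or in a Carnot group of step two. The formula involves only Hausdorff contents and a cone condition. It rests on a quantitative rectifiability theorem valid for every set of finite perimeter. As an application we give an explicit geometric description of the traces of $W^{1,1}$ on an arbitrary compact set.
\end{abstract}

\maketitle

\section{Introduction}
This article concerns the geometric meaning of the $1$-capacity of a condenser. For a single compact set the matter was settled by the boxing inequality of Gustin~\cite{Gus}: the $1$-capacity is comparable to the Hausdorff content $\h$ of codimension one. This fact underlies potential theory for $p=1$, see \cite{FZ} for Euclidean spaces and \cite{KKST}, \cite{HakKin} for metric spaces.

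For two disjoint compact sets $E$ and $F$, Hakkarainen and Shanmugalingam~\cite{HS} proved that the $1$-modulus $\modo(E,F)$ of the curves joining them equals the locally Lipschitz $1$-capacity. By the coarea formula it is therefore the least perimeter needed to separate $E$ from $F$. These descriptions are all variational, and they do not tell how to read the number off from the sets. The boxing inequality gives only the lower bound $\min\{\h(E),\h(F)\}$, which is far too small when the plates are intertwined.

Our aim is to find the missing term. Let $\sep(E,F)$ be the least content that must be deleted before the plates lie on opposite sides of a Lipschitz graph of a fixed slope. We prove that
\[
\modo(E,F)\approx\min\{\h(E),\h(F)\}+\sup\sum_i\sep(E\cap P_i,F\cap P_i).
\]
The supremum is over finite sequences of balls $B_i$ with nondecreasing radii, and $P_i=\overline{B_i}\setminus\bigcup_{j<i}3B_j$. A greedy choice of the balls already gives the right value. Lipschitz graphs play no role for one plate, but Example~\ref{ex} shows that they cannot be dropped here. The formula holds in $\R^n$, $n\ge2$, and in all Carnot groups of step two. To our knowledge it is new already in the plane.

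The main step is a structure theorem. Every set $U$ of finite perimeter has a family of exceptional balls, of total size controlled by the perimeter, such that in \emph{every} ball $U$ is a Lipschitz epigraph outside the exceptional balls of smaller radius. This is a quantitative counterpart of the rectifiability theorems of De Giorgi and of Franchi, Serapioni and Serra Cassano~\cite{FSSC}, in the spirit of the corona decompositions of David and Semmes~\cite{DS}. Those decompositions require Ahlfors regularity. The closest results known to us are due to Young~\cite{You} and, in Heisenberg groups, Naor and Young~\cite{NY}, who first split a cellular cycle or set into regular pieces. We work with the set itself. We construct a bounded vector field scale by scale, correcting it wherever this increases its flux through the boundary. The total flux cannot exceed the perimeter, so corrections are rare. The construction resembles that of Bourgain and Brezis~\cite{BB}. We also borrow from Cheeger, Kleiner and Naor~\cite{CKN} the idea of summing over scales the failure of monotonicity along horizontal lines.

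Condensers with arbitrary plates arise in the Whitney problem of describing the traces of $W^{1,p}(\R^n)$ on a given set. Shvartsman~\cite{Shv} solved this problem for $p>n$. For $1<p\le n$ we refer to \cite{TV} for thick sets, and to Tyulenev~\cite{Tyu1} for an almost sharp description on compact sets. The latter paper records the problem as open for $1\le p\le n$ and sets $p=1$ aside as special. For $p=1$ and regular sets see \cite{Gag} and \cite{Tyu2}. Our formula gives an explicit criterion and an explicit trace norm for $p=1$. They have the same form for every compact set and involve no auxiliary measure or kernel.

Section~2 contains the definitions. In Section~3 we prove the structure theorem (Theorem~\ref{corona}), in Section~4 the formula for the modulus (Theorem~\ref{main}), and in Section~5 the trace theorem (Theorem~\ref{trace}). We do not treat groups of higher step or general metric spaces.

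\section{Preliminaries}
Let $\G$ be a Carnot group with Lie algebra $V_1\oplus V_2$, where $V_2=[V_1,V_1]$ is central and $V_1$ carries an inner product. The case $V_2=0$ is Euclidean space. We assume that $Q=\dim V_1+2\dim V_2\ge2$. We write $0$ for the identity, $d$ for the Carnot--Carath\'eodory distance, and $\mu$ for the Haar measure with $\mu(B(x,r))=r^Q$. Balls are open. The space $(\G,d,\mu)$ is complete, geodesic and doubling, and it supports a $(1,1)$-Poincar\'e inequality, see~\cite[Section~11]{HK}.

For $v\in V_1$ let $X_v$ be the corresponding left invariant vector field. Its flow $x\mapsto x\exp(sv)$ preserves $\mu$. The horizontal gradient is denoted by $\nabla$. The projection $\pi:\G\to V_1$ is a $1$-Lipschitz homomorphism. A \emph{half-space} with unit normal $e\in V_1$ is a set $H=\{y:\langle\pi(y),e\rangle\ge t\}$. Note that $\dist(y,H)=(t-\langle\pi(y),e\rangle)_+$.

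The \emph{Hausdorff content of codimension one} is
\[
\h(A)=\inf\Big\{\sum_i r_i^{Q-1}: A\subset\bigcup_i B(x_i,r_i)\Big\}.
\]
Its null sets are the sets of zero $1$-capacity~\cite{HakKin}, and \emph{quasieverywhere} (q.e.) means outside such a set. The \emph{cutoff} of a ball $B$ of radius $r$ is $\psi=(1-\dist(\cdot,B)/r)_+$. It satisfies $\|\nabla\psi\|_1\le2^Qr^{Q-1}$.

If the distributional horizontal gradient $Du$ of $u\in L^1_{\mathrm{loc}}$ is a measure, we write $\|Du\|$ for its variation. The perimeter of a measurable set $U$ is $P(U,\cdot)=\|D\chi_U\|$, and $P(U)=P(U,\G)$. The perimeter measure is carried by $\partial U$ and vanishes on sets of zero content~\cite{Amb}. We use the coarea formula and the relative isoperimetric inequality~\cite{GN},
\[
\|Du\|(A)=\int_\R P(\{u>t\},A)\,dt,\qquad
\min\{\mu(B\cap U),\mu(B\setminus U)\}\le CrP(U,B),
\]
for Borel sets $A$ and balls $B$ of radius $r$. By $U^1$ and $U^0$ we denote the sets of points where $U$ has density one and zero. We recall the boxing inequality in a local form, with the usual proof, see~\cite{KKST}.

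\begin{lemma}\label{boxing}
For every set $U$ of finite perimeter and every ball $B$,
\[
\min\{\h(U^1\cap B),\h(U^0\cap B)\}\le CP(U,3B).
\]
\end{lemma}

\begin{proof}
Let $r$ be the radius of $B$. By symmetry assume that $\mu(U\cap B)\le\mu(B)/2$. For $x\in U^1\cap B$ there is, by continuity, an $r_x\le2r$ such that $U$ occupies exactly the fraction $1-2^{-Q-1}$ of $B(x,r_x)$. Then $r_x^{Q-1}\le CP(U,B(x,r_x))$, and the $5r$-covering lemma gives the claim.
\end{proof}

For disjoint compact sets $E$ and $F$ let $\capo(E,F)=\inf\|\nabla v\|_1$, where $v$ ranges over the \emph{admissible} functions: those locally Lipschitz $v:\G\to[0,1]$ with $v=1$ on $E$ and $v=0$ on $F$. Let $\modo(E,F)$ be the infimum of $\int\varrho\,d\mu$ over Borel functions $\varrho\ge0$ with $\int_\gamma\varrho\,ds\ge1$ for all rectifiable curves $\gamma$ joining $E$ to $F$. Since $|\nabla v|$ is the minimal weak upper gradient of $v$, the main result of \cite[Section~3]{HS} gives
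\begin{equation}\label{modcap}
\modo(E,F)=\capo(E,F).
\end{equation}

Let $L^{1,1}$ be the class of Newtonian functions $u\in N^{1,1}_{\mathrm{loc}}(\G)$ with $\nabla u\in L^1$, see~\cite{Sha}. These are the precise representatives of Sobolev functions with integrable gradient. We need three facts.
\begin{enumerate}[(F1)]
\item Quasievery point is a Lebesgue point of $u\in L^{1,1}$, see~\cite{KKST}.
\item Every $u\in L^{1,1}$ is \emph{quasicontinuous}: there are open sets $W$ of arbitrarily small content such that the restriction of $u$ to the complement of $W$ is continuous. See \cite{BBS}, and \cite{KKST} for the passage from capacity to content.
\item If $\sum\|\nabla u_k\|_1<\infty$ and $\sum u_k$ converges on a set of positive content, then it converges q.e.\ to some $u\in L^{1,1}$ with $\|\nabla u\|_1\le\sum\|\nabla u_k\|_1$.
\end{enumerate}
For (F3), the Poincar\'e inequality gives constants $c_k$ such that $\sum(u_k-c_k)$ converges absolutely in $N^{1,1}$ on every ball, and hence q.e. The hypothesis then forces $\sum c_k$ to converge.

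\emph{From now on a number $0<\theta<1$ is fixed. Constants denoted by $C$, and those implicit in $\approx$, depend only on $\G$ and $\theta$.}

\begin{definition}
A pair $(E,F)$ of subsets of $\G$ is \emph{ordered} if there is a unit vector $e\in V_1$ such that
\[
\langle\pi(b)-\pi(a),e\rangle\le\theta\,d(a,b)\qquad\text{for all }a\in E,\ b\in F.
\]
For an arbitrary pair we set
\[
\sep(E,F)=\inf\{\h(A):(E\setminus A,F\setminus A)\text{ is ordered}\}.
\]
A \emph{chain} is a finite sequence of balls $B_1,\dots,B_m$ with nondecreasing radii. Its \emph{pieces} are the sets $P_i=\overline{B_i}\setminus\bigcup_{j<i}3B_j$. Taking the supremum over all chains, we define
\[
\bx(E,F)=\min\{\h(E),\h(F)\}+\sup\sum_i\sep(E\cap P_i,F\cap P_i).
\]
\end{definition}

\begin{remark}
In $\R^n$ a pair of nonempty sets is ordered exactly when they lie in the closed epigraph and the closed hypograph of a function on $e^\perp$ with Lipschitz constant at most $\theta/\sqrt{1-\theta^2}$. Both $\sep$ and $\bx$ increase with the sets, ignore sets of zero content, and vanish if one set is empty.
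\end{remark}

\begin{example}\label{ex}
Let $\G=\R^2$. If the segments $[0,1]\times\{j/m\}$, $0\le j\le m$, are given alternately to $E$ and $F$, then $\capo(E,F)\ge m$ while both contents are at most one. So the sum is needed.

Next let $E=[0,1]\times\{10^{-k}:1\le k\le m\}$ and let $F$ be its reflection in the first axis. Enclosing $E$ in a rectangle shows that $\capo(E,F)\le3$. Form a chain from the balls of radius $2\cdot10^{-k}$ centred on $[0,1]\times\{0\}$ at the multiples of $10^{1-k}$, for $k=m,\dots,1$. A piece of level $k$ contains segments of both $E$ and $F$ of length $10^{-k}$, so
\[
\sum_i\min\{\h(E\cap P_i),\h(F\cap P_i)\}\ge m/20.
\]
Thus $\sep$ cannot be replaced by the smaller of the two contents.
\end{example}

\section{Ordering a set of finite perimeter}
In this section $U$ is a measurable set with $P(U)<\infty$, and $\chi=\chi_U$. We single out two kinds of exceptional balls, bound their total size, and show that elsewhere $U$ is close to a half-space whose normal does not depend on the scale.

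Let $N$ be a large integer, to be chosen later. For $k\in\Z$ let $r_k=2^{-k}$ and let $\Lambda_k$ be a maximal $r_k$-separated set, so that the balls $B(z,r_k)$, $z\in\Lambda_k$, cover $\G$. We regard the sets $\Lambda_k$ as disjoint, and write $r_z=r_k$ for $z\in\Lambda_k$. Let $\{\psi_z\}_{z\in\Lambda_k}$ be a partition of unity by nonnegative $C/r_k$-Lipschitz functions, with $\psi_z$ supported in $B(z,2r_k)$.

We define Lipschitz maps $\xi_k:\G\to V_1$ with $|\xi_k|\le1$ by recursion. Given $\xi_k$, call $z\in\Lambda_k$ \emph{active} if there are a unit vector $v_z\in V_1$ and a $1/r_k$-Lipschitz function $\varphi_z:\G\to[0,1]$ such that
\begin{equation}\label{active}
\int\varphi_z\psi_z\,\langle v_z-\xi_k,dD\chi\rangle\ge r_k^{Q-1}/N.
\end{equation}
Make such a choice for each active $z$, and set
\[
\xi_{k+1}=\xi_k+\sum_{z\in\Lambda_k\text{ active}}\varphi_z\psi_z\,(v_z-\xi_k).
\]
Pointwise this is a convex combination of $\xi_k$ and unit vectors, so $|\xi_{k+1}|\le1$. The left side of \eqref{active} is at most $2P(U,B(z,2r_k))$. Hence the sum is finite, and it is empty if $r_k^{Q-1}>2NP(U)$. We start the recursion by putting $\xi_k=0$ for all such $k$.

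\begin{lemma}\label{field}
We have $\Lip\xi_k\le C/r_k$ for all $k$, and $\sum_{z\text{ active}}r_z^{Q-1}\le NP(U)$.
\end{lemma}

\begin{proof}
In the convex combination the coefficient of $\xi_k$ lies in $[0,1]$. The functions $\varphi_z\psi_z$ are $C/r_k$-Lipschitz and their supports have bounded overlap. Hence $\Lip\xi_{k+1}\le\Lip\xi_k+C/r_k$, which gives the first claim. Summing \eqref{active} over the active points of all generations before $k$ yields
\[
\frac1N\sum r_z^{Q-1}\le\int\langle\xi_k,dD\chi\rangle\le P(U).\qedhere
\]
\end{proof}

The fields $\xi_k$ do not detect regions where $U$ and its complement are finely mixed. For these we use a variant of the non-monotonicity of~\cite{CKN}. Fix an orthonormal basis $\{v_i\}$ of $V_1$, and put
\begin{align*}
\omega_i(x,s)&=|\chi(x\exp(sv_i))-\chi(x)|,\\
\tau(x,s)&=\sum_i\big[\omega_i(x,s)+\omega_i(x\exp(sv_i),s)-\omega_i(x,2s)\big].
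\end{align*}
Each bracket is nonnegative. Call $z\in\Lambda_k$ \emph{rough} if
\[
\int_{r_k/N}^{r_k}\int_{B(z,2Nr_k)}\tau(x,s)\,d\mu(x)\,\frac{ds}{s^2}\ge r_k^{Q-1}/N.
\]
Call $z\in\Lambda_k$ \emph{bad} if it is rough, or if $B(z,2Nr_k)$ meets $B(z',2r_j)$ for some active $z'\in\Lambda_j$ with $k-N\le j\le k$.

\begin{lemma}\label{bad}
We have $\sum_{z\text{ bad}}r_z^{Q-1}\le C_NP(U)$, where $C_N$ depends only on $\G$ and $N$.
\end{lemma}

\begin{proof}
The functions $a_i(s)=s^{-1}\int\omega_i(x,s)\,d\mu(x)$ are bounded by $P(U)$, and
\[
\int\tau(x,s)\,d\mu(x)=2s\sum_i\big(a_i(s)-a_i(2s)\big).
\]
Integration against $ds/s^2$ telescopes and gives $\int_0^\infty\int\tau\,d\mu\,ds/s^2\le CP(U)$. The regions of integration in the definition of roughness have overlap at most $C_N$, so the rough points satisfy the estimate. Each active point makes at most $C_N$ points bad, none of them of an earlier generation, and Lemma~\ref{field} applies.
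\end{proof}

We say that $x\in\G$ is \emph{$k$-good} if it lies in no ball $B(z,r_k)$ with $z\in\Lambda_k$ bad.

\begin{lemma}\label{flat}
For every $\ep>0$ there is $N$, depending only on $\G$ and $\ep$, with the following property. If $x$ is $k$-good and $e$ is a unit vector with $\xi_k(x)=|\xi_k(x)|e$, then there is a half-space $H$ with normal $e$ such that
\[
\mu\big((U\triangle H)\cap B(x,10r_k)\big)\le\ep r_k^Q.
\]
\end{lemma}

\begin{proof}
Suppose that there is a counterexample for every $N$. After a translation and a dilation we have $x=0$ and $k=0$. Denote the resulting objects by $\chi^N$, $\omega_i^N$, $\tau^N$, $\xi^N=\xi_0$ and $e^N$, and write $B_R=B(0,R)$. The ball $B_N$ is contained in $B(z,2N)$ for some $z\in\Lambda_0$ that is not bad. Consequently:
\begin{enumerate}[(a)]
\item $\int_{1/N}^1\int_{B_N}\tau^N\,d\mu\,ds\le1/N$;
\item on $B_N$ we have $\xi_0=\xi_{-N}$, so $\xi^N$ is $C2^{-N}$-Lipschitz there;
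\item no $z'\in\Lambda_0$ for which the support of $\psi_{z'}$ meets $B_N$ is active.
\end{enumerate}
Pass to a subsequence along which $\chi^N$ converges weakly$^*$ in $L^\infty$, $e^N\to e$, and $\xi^N$ converges locally uniformly to a constant $\lambda e$ with $0\le\lambda\le1$. By (a) we may also assume that $\tau^N(\cdot,s)\to0$ in $L^1_{\mathrm{loc}}$ for a.e.\ $s\in(0,1)$.

We first show that $\chi^N$ converges in $L^1_{\mathrm{loc}}$. Fix $i$ and let
\[
w(s,R)=\limsup_{N\to\infty}\int_{B_R}\omega_i^N(y,s)\,d\mu(y).
\]
Integrating the $i$th bracket of $\tau^N$ over $B_{R+s}$ gives $2w(s,R)\le w(2s,R+s)$ for a.e.\ $s\in(0,1)$ and all $R$. We iterate until the step lies in $[1,2)$, and use $\omega_i^N\le1$. This gives $w(s,R)\le s\,\mu(B_{R+2})$ for a.e.\ $s\in(0,1)$. Every $s\in(0,1)$ is a sum of two such numbers, and negative steps are handled by a change of variables. Thus $w(s,R)\le C_R|s|$ whenever $|s|<1$.

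Every $g\in\G$ is a product of at most $C$ factors $\exp(sv_i)$ with $|s|\le Cd(0,g)$: one first matches $\pi(g)$, and then corrects the central part by commutators. Hence for small $g$,
\[
\limsup_{N\to\infty}\int_{B_R}|\chi^N(yg)-\chi^N(y)|\,d\mu(y)\le C_R\,d(0,g).
\]
Let $A_\rho\chi^N(y)$ be the average of $\chi^N$ over $B(y,\rho)$. Averaging over $g\in B_\rho$ and using Fatou's lemma, we get
\[
\limsup_{N\to\infty}\|\chi^N-A_\rho\chi^N\|_{L^1(B_R)}\le C_R\,\rho
\]
for small $\rho$. For fixed $\rho$ the functions $A_\rho\chi^N$ converge boundedly and pointwise. So $\chi^N$ is a Cauchy sequence in $L^1_{\mathrm{loc}}$, and its limit $\chi^\infty$ is a characteristic function.

Now let $\varphi:\G\to[0,1]$ be smooth, compactly supported and $1$-Lipschitz, and let $v\in V_1$ be a unit vector. Writing $\varphi=\sum\varphi\psi_z$ and using (c), we obtain for large $N$
\[
-\int\chi^N\dive\big(\varphi\,(v-\xi^N)\big)\,d\mu=\int\varphi\,\langle v-\xi^N,dD\chi^N\rangle\le C_\varphi/N.
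\]
By (b) we can pass to the limit, and we find that $X_{\lambda e-v}\chi^\infty\ge0$ as a distribution. The closed convex cone generated by the vectors $\lambda e-v$ contains $\{v':\langle v',e\rangle\ge0\}$. Therefore
\[
X_e\chi^\infty\ge0,\qquad X_v\chi^\infty=0\quad\text{for all }v\perp e.
\]

We finish as in~\cite{FSSC}. For $v\perp e$ the function $\chi^\infty$ is invariant under right translation by $\exp(sv)$. As the step is at most two, this gives $(X_e+s[X_v,X_e])\chi^\infty\ge0$ for all $s\in\R$, and so $[X_v,X_e]\chi^\infty=0$. Also $[X_v,X_{v'}]\chi^\infty=0$ for $v,v'\perp e$. Thus $V_2$ annihilates $\chi^\infty$, and $\chi^\infty$ is a nondecreasing function of $\langle\pi(\cdot),e\rangle$. On $B_{10}$ it is therefore the characteristic function of $\{\langle\pi(\cdot),e\rangle\ge t\}$ for some $t\in\R$. For large $N$ the half-space $\{\langle\pi(\cdot),e^N\rangle\ge t\}$ satisfies the conclusion, a contradiction.
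\end{proof}

We can now prove the structure theorem.

\begin{theorem}\label{corona}
Let $U\subset\G$ be measurable with $P(U)<\infty$. Then there is a countable family of balls $B(z,r_z)$ with
\[
\sum_z r_z^{Q-1}\le CP(U)
\]
and with the following property. If $A_r$ is the union of those balls in the family whose radius is at most $r$, then for every ball $B$ of radius $r$ the pair
\[
\big((U^1\cap\overline B)\setminus A_r,\ (U^0\cap\overline B)\setminus A_r\big)
\]
is ordered.
\end{theorem}

\begin{proof}
Let $\sigma=\theta/4$, and choose $\ep>0$ with $2\ep<(\sigma/4)^Q$. Suppose that $H$ and $H'$ are half-spaces with $\mu((H\triangle H')\cap B(y,\rho))\le2\ep\rho^Q$. Then for $0\le s\le\sigma$,
\begin{equation}\label{transfer}
\dist(y,H')\le s\rho\quad\text{implies}\quad\dist(y,H)\le(s+\sigma/2)\rho.
\end{equation}
Indeed, $H'\cap B(y,(s+\sigma/2)\rho)$ contains a ball of radius $\sigma\rho/4$, and this ball must meet $H$. The same holds for the complements of $H$ and $H'$. By compactness and scaling we may take $\ep$ so small that, in addition, the normals of two half-spaces differ by at most $\theta/2$ whenever
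\begin{equation}\label{normals}
\dist(y,\partial H)\le5\rho\quad\text{and}\quad\mu\big((H\triangle H')\cap B(y,6\rho)\big)\le2\ep\rho^Q.
\end{equation}
Choose $N$ by Lemma~\ref{flat}, and take the balls $B(z,r_z)$ with $z$ bad. Lemma~\ref{bad} gives the bound for the sum.

Let $B$ have radius $r$, and let $r_m\le r<2r_m$. A point $x\in\overline B\setminus A_r$ is $k$-good for all $k\ge m$. In particular $\psi_z(x)=0$ for every active $z$ of these generations, so $\xi_k(x)=\xi_m(x)$ for $k\ge m$. Hence Lemma~\ref{flat} provides half-spaces $H_k(x)$, $k\ge m$, with \emph{one and the same} normal $e(x)$.

Let $a\in U^1$ and $b\in U^0$ be points of $\overline B\setminus A_r$. If there is no such pair, there is nothing to prove. We claim that
\begin{equation}\label{side}
\dist(a,H_k(a))\le\sigma r_k,\qquad\dist(b,\G\setminus H_k(b))\le\sigma r_k
\end{equation}
for all $k\ge m$. For large $k$ the set $U$ fills more than half of $B(a,\sigma r_k)$, so this ball meets $H_k(a)$. The step from $k+1$ to $k$ is \eqref{transfer} with $\rho=r_k$ and $s=\sigma/2$. The argument for $b$ is the same.

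If $k\ge m$ and $d(a,b)\le4r_k$, then both $H_k(a)$ and $H_k(b)$ approximate $U$ on $B(b,r_k)$. So \eqref{transfer} and \eqref{side} give
\begin{equation}\label{other}
\dist(b,\G\setminus H_k(a))\le2\sigma r_k.
\end{equation}
Since $0<d(a,b)<4r_m$, there is $k\ge m$ with $2r_k<d(a,b)\le4r_k$. For this $k$, \eqref{side} and \eqref{other} yield
\[
\langle\pi(b)-\pi(a),e(a)\rangle\le3\sigma r_k\le\tfrac\theta2\,d(a,b).
\]
Finally, fix one point $x\in\overline B\setminus A_r$. By \eqref{side} and \eqref{other} with $k=m$ we have $\dist(a,\partial H_m(a))\le5r_m$. Moreover $B(a,6r_m)\subset B(x,10r_m)$. Thus $H_m(a)$ and $H_m(x)$ satisfy \eqref{normals} with $y=a$ and $\rho=r_m$, and $|e(a)-e(x)|\le\theta/2$. It follows that the pair is ordered by the vector $e(x)$.
\end{proof}

\section{Modulus of condensers and Hausdorff content}
We begin with the lower bound for the modulus. The pieces of a chain are defined so that no exceptional ball of Theorem~\ref{corona} is used twice.

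\begin{lemma}\label{lower}
Let $E$ and $F$ be bounded sets and let $U$ be measurable. If $E\subset U^1$ and $F\subset U^0$ up to sets of zero content, then $\bx(E,F)\le CP(U)$.
\end{lemma}

\begin{proof}
We may assume that $P(U)<\infty$. Lemma~\ref{boxing}, applied to a large ball, bounds the first term of $\bx(E,F)$. Let $B_1,\dots,B_m$ be a chain. Let $\mathcal S_i$ consist of those balls from Theorem~\ref{corona} that meet $P_i$ and whose radius is at most that of $B_i$. Then
\[
\sep(E\cap P_i,F\cap P_i)\le\sum_{B(z,r_z)\in\mathcal S_i}r_z^{Q-1}.
\]
A ball in $\mathcal S_j$ is contained in $3B_j$, so it misses $P_i$ for all $i>j$. Hence the families $\mathcal S_i$ are disjoint, and we sum over $i$.
\end{proof}

For the upper bound we construct admissible functions. The first step is the case of an ordered pair.

\begin{lemma}\label{ordered}
If $(E,F)$ is an ordered pair of disjoint compact subsets of a closed ball of radius $r$, then $\capo(E,F)\le Cr^{Q-1}$.
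\end{lemma}

\begin{proof}
We may assume that both sets are nonempty. Let $e$ order the pair, let $\theta'=(1+\theta)/2$, and put
\[
g(y)=\max_{a\in E}\big[\langle\pi(y)-\pi(a),e\rangle-\theta'd(y,a)\big].
\]
Then $g\ge0$ on $E$ and $g\le-\kappa$ on $F$, where $\kappa=(\theta'-\theta)\dist(E,F)>0$. Moreover $g$ is $2$-Lipschitz and $X_eg\ge1-\theta'$ a.e. So $v=\min\{1,(1+g/\kappa)_+\}$ is admissible and satisfies $|\nabla v|\le CX_ev$ a.e. If $\psi$ is the cutoff of the ball, then $\psi v$ is admissible too. An integration by parts gives
\[
\|\nabla(\psi v)\|_1\le C\int\psi X_ev\,d\mu+\|\nabla\psi\|_1\le C\|\nabla\psi\|_1\le Cr^{Q-1}.\qedhere
\]
\end{proof}

Now fix disjoint compact sets $E$ and $F$. For a closed set $Z$ we abbreviate
\[
c(Z)=\capo(E\cap Z,F\cap Z),\qquad s(Z)=\sep(E\cap Z,F\cap Z).
\]
From here on $r_j$ denotes the radius of the ball $B_j$.

\begin{lemma}\label{glue}
For every closed set $Z$ and every countable family of balls $B_j$,
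\[
c(Z)\le c\Big(Z\setminus\bigcup_jB_j\Big)+\sum_j\Big(c(Z\cap\overline{2B_j})+Cr_j^{Q-1}\Big).
\]
\end{lemma}

\begin{proof}
Let $v$ be admissible for $c(Z\setminus\bigcup B_j)$ and $v_j$ for $c(Z\cap\overline{2B_j})$. Replacing $v$ by a truncation of $(v-\eta)/(1-2\eta)$ with small $\eta>0$, we may assume that it equals $1$ and $0$ on neighbourhoods of its two plates. By compactness, the points of $(E\cup F)\cap Z$ at which $v$ has the wrong value are then covered by finitely many $B_j$.

For each of these balls in turn, replace $v$ by $(1-\psi_j)v+\psi_jv_j$, where $\psi_j$ is the cutoff of $B_j$. On $(E\cup F)\cap Z$ this keeps the correct values and corrects those in $B_j$. It increases $\|\nabla v\|_1$ by at most $\|\nabla v_j\|_1+Cr_j^{Q-1}$.
\end{proof}

\begin{lemma}\label{local}
Let $Z$ be closed and $\rho>0$. Suppose that $s(Z\cap\overline B)<2^{-Q}r^{Q-1}$ for all balls $B$ of radius $r\le\rho$. Then $c(Z\cap\overline B)\le Cr^{Q-1}$ for all balls $B$ of radius $r\le12\rho$.
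\end{lemma}

\begin{proof}
Let $M$ be the supremum of $r^{1-Q}c(Z\cap\overline B)$ over balls of radius $r\le\rho$. It is finite, since $c(Z\cap\overline B)$ is at most $\capo(E,F)<\infty$ and vanishes for $2r<\dist(E,F)$.

Given such a ball, choose balls $B_j$ with $\sum r_j^{Q-1}<2^{-Q}r^{Q-1}$ whose removal from $Z\cap\overline B$ leaves the plates ordered. Then $2r_j\le\rho$. Lemmas~\ref{glue} and~\ref{ordered} give
\[
c(Z\cap\overline B)\le Cr^{Q-1}+(2^{Q-1}M+C)\,2^{-Q}r^{Q-1}.
\]
Hence $M\le C+M/2$, and so $M\le C$. If $\rho<r\le12\rho$, we cover $\overline B$ by boundedly many balls of radius $\rho/2$ and apply Lemma~\ref{glue} once more.
\end{proof}

A \emph{greedy chain} for $(E,F)$ is obtained as follows. Start with $Z=\G$, and go through the radii $\rho\in2^\Z$ in increasing order. As long as there is a ball $B$ of radius $\rho$ with
\begin{equation}\label{greedy}
s(Z\cap\overline B)\ge4^{-Q}\rho^{Q-1},
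\end{equation}
append any such ball to the chain and replace $Z$ by $Z\setminus3B$. Nothing is chosen if $2\rho<\dist(E,F)$ or $4^{-Q}\rho^{Q-1}>\h(E)$. The chosen balls of radius $\rho$ meet $E$ and have $2\rho$-separated centres. So the chain is finite, and it may be empty. We arrive at the main theorem.

\begin{theorem}\label{main}
Let $E$ and $F$ be disjoint compact subsets of $\G$. Then
\[
\modo(E,F)=\capo(E,F)\approx\bx(E,F).
\]
Moreover, for every greedy chain $B_1,\dots,B_m$,
\[
\modo(E,F)\approx\min\{\h(E),\h(F)\}+\sum_{i=1}^mr_i^{Q-1}.
\]
\end{theorem}

\begin{proof}
The equality is \eqref{modcap}. If $v$ is admissible, then Lemma~\ref{lower} applies to $U=\{v>t\}$ for every $0<t<1$. The coarea formula gives $\bx(E,F)\le C\capo(E,F)$.

Take a greedy chain, and let $Z_i=\G\setminus\bigcup_{j\le i}3B_j$. Once the radius $\rho$ has been dealt with, \eqref{greedy} fails for all dyadic radii up to $\rho$, and it continues to fail as $Z$ shrinks. Rounding radii up to dyadic ones, we see that $Z_{i-1}$ satisfies the hypothesis of Lemma~\ref{local} with $\rho=r_i/2$. Likewise $Z_m$ satisfies it for every $\rho$. Lemma~\ref{glue}, applied to the single ball $3B_i$, now gives
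\[
c(Z_{i-1})\le c(Z_i)+c(Z_{i-1}\cap\overline{6B_i})+Cr_i^{Q-1}\le c(Z_i)+Cr_i^{Q-1}.
\]
Next apply Lemmas~\ref{glue} and~\ref{local} to $Z_m$ and an arbitrary cover of $E$, or of $F$, by balls. One plate is then empty outside the cover, and we get $c(Z_m)\le C\min\{\h(E),\h(F)\}$. Altogether,
\[
\capo(E,F)=c(Z_0)\le C\Big(\min\{\h(E),\h(F)\}+\sum_ir_i^{Q-1}\Big)\le C\bx(E,F).
\]
The last inequality follows from \eqref{greedy}, because $Z_{i-1}\cap\overline{B_i}=P_i$.
\end{proof}

\section{Traces on compact sets}
Let $S\subset\G$ be compact. For $f:S\to\R$ define
\[
V(f)=\sup\sum_j(t_j-t_{j-1})\bx\big(\{f\ge t_j\},\{f\le t_{j-1}\}\big),
\]
where the supremum is over finite sequences $t_0<t_1<\dots<t_m$. We consider three conditions, which parallel those of the Banach--Zaretsky theorem on the line.
\begin{enumerate}[(i)]
\item $f$ is quasicontinuous on $S$.
\item $V(f)<\infty$.
\item If $Z\subset S$ is compact and $\mu(Z)=0$, then $\h(Z\cap\{f=t\})=0$ for a.e.\ $t\in\R$.
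\end{enumerate}

In the next two lemmas we assume that these conditions hold and that $0\le f\le1$. Call a compact set $K\subset S$ \emph{tame} if $f|_K$ is continuous. For such $K$ and a partition $T=\{t_j\}$ of $[0,1]$ put
\[
m_T(K)=\sum_j(t_j-t_{j-1})\capo\big(K\cap\{f\ge t_j\},K\cap\{f\le t_{j-1}\}\big).
\]
This quantity increases when $T$ is refined. By Theorem~\ref{main},
\begin{equation}\label{mK}
m(K):=\sup_Tm_T(K)\le CV(f).
\end{equation}

\begin{lemma}\label{extend}
If $K$ is tame and $\ep>0$, then there is a continuous $w\in L^{1,1}$ with $0\le w\le1$, $w=f$ on $K$, and $\|\nabla w\|_1\le3m(K)+5\ep$.
\end{lemma}

\begin{proof}
Let $M_k$ be the infimum of $\|\nabla v\|_1$ over locally Lipschitz functions $v$ with $|v-f|\le2^{-k}$ on $K$. Take a partition of mesh at most $2^{-k}$, and add up admissible functions for its condensers with the weights $t_j-t_{j-1}$. This shows that $M_k\le m(K)$.

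Choose competitors $v_k$ with $\|\nabla v_k\|_1\le M_k+2^{-k}\ep$. Put $u_1=v_1$ and $u_{k+1}=u_k+q_k$, where $q_k$ is $v_{k+1}-u_k$ truncated at $\pm2^{1-k}$. By induction $u_k=v_k$ on $K$. So the function $\tilde u=v_{k+1}-q_k$ equals $v_k$ on $K$, and $\|\nabla\tilde u\|_1\ge M_k$. Since $|\nabla u_{k+1}|+|\nabla\tilde u|=|\nabla u_k|+|\nabla v_{k+1}|$ a.e., we get
\[
\|\nabla u_{k+1}\|_1\le\|\nabla u_k\|_1+M_{k+1}-M_k+2^{-k-1}\ep.
\]
Thus $\|\nabla u_k\|_1\le m(K)+\ep$ for all $k$. The functions $u_k$ converge uniformly to a continuous $u$ with $u=f$ on $K$. Along a subsequence the measures $|\nabla u_k|\,d\mu$ converge weakly$^*$ to a measure $\nu$. Both $\nu$ and $\|Du\|$ have mass at most $m(K)+\ep$.

Let $\{\varphi_j\}_{j\ge1}$ be a locally finite partition of unity on $\G\setminus K$ by Lipschitz functions with compact support in that set. Choose $k_j$ so that
\[
\int\varphi_j|\nabla u_{k_j}|\,d\mu\le\int\varphi_j\,d\nu+2^{-j}\ep,\qquad
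(1+\|\nabla\varphi_j\|_1)\sup|u_{k_j}-u|\le2^{-j}\ep.
\]
The function $w=u+\sum_j\varphi_j(u_{k_j}-u)$ is continuous, equals $f$ on $K$, and is locally Lipschitz outside $K$. By the Leibniz rule, $\|Dw\|(\G)\le3m(K)+5\ep$.

Let $Z\subset K$ be compact with $\mu(Z)=0$. The measure $P(\{w>t\},\cdot)$ is carried by $\{w=t\}$, so by (iii) it vanishes on $Z$ for a.e.\ $t$. The coarea formula gives $\|Dw\|(Z)=0$. Hence $Dw$ is absolutely continuous, and $w\in L^{1,1}$. It remains to truncate $w$ to $[0,1]$.
\end{proof}

\begin{lemma}\label{small}
For every $\ep>0$ there is $\eta>0$ such that $m(K)\le\ep$ for all tame $K$ with $\h(K)<\eta$.
\end{lemma}

\begin{proof}
By \eqref{mK}, the supremum $M$ of $m$ over all tame sets is finite. Choose a tame $K'$ and a partition $T'$ with $m_{T'}(K')>M-\ep/2$. Let $K$ be tame with $\h(K)<\eta$, and cover it by finitely many balls $B_i$ with $\sum r_i^{Q-1}<\eta$. If $\eta$ is small in terms of $K'$ and $T'$, then no $2B_i$ meets both plates of a condenser occurring in $m_{T'}(K')$. Let $\psi$ be the maximum of the cutoffs of the balls $B_i$.

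The set $K\cup K'$ is tame. Let $T$ refine $T'$, and fix an interval of $T$. Let $v$ be admissible for the corresponding condenser of $K\cup K'$, and let $(E',F')$ be the condenser of $K'$ for the interval of $T'$ that contains the given one. Let $\psi'$ be the maximum of the cutoffs of those $B_i$ for which $2B_i$ meets $E'$, or zero if there are none. Then $\psi v$ is admissible for the condenser of $K$, and $(1-\psi)v+\psi'$ is admissible for $(E',F')$. The $L^1$-norms of their gradients add up to at most $\|\nabla v\|_1+C\eta$.

Multiplying by the lengths of the intervals of $T$ and summing, we get
\[
m_T(K)+m_{T'}(K')\le m_T(K\cup K')+C\eta\le M+C\eta.
\]
Thus $m(K)\le\ep/2+C\eta$, which proves the lemma.
\end{proof}

\begin{theorem}\label{trace}
Let $S\subset\G$ be compact. A function $f:S\to\R$ agrees q.e.\ on $S$ with a function in $L^{1,1}$ if and only if it satisfies \textup{(i)}, \textup{(ii)} and \textup{(iii)}. In that case
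\[
\inf\{\|\nabla u\|_1:u\in L^{1,1},\ u=f\text{ q.e.\ on }S\}\approx V(f).
\]
\end{theorem}

\begin{proof}
Suppose that $f=u$ q.e.\ on $S$, where $u\in L^{1,1}$, and write $U_t=\{u>t\}$. Condition (i) follows from (F2). By (F1) we have $\{u>t\}\subset U_t^1$ and $\{u<t\}\subset U_t^0$ up to a set of zero content. So Lemma~\ref{lower} gives
\[
\bx(\{f\ge t_j\},\{f\le t_{j-1}\})\le CP(U_t)\qquad\text{for }t_{j-1}<t<t_j,
\]
and the coarea formula yields $V(f)\le C\|\nabla u\|_1$.

To prove (iii), fix a ball $B$ and let $a(t)=\h(B\cap\{u=t\})$. If $a(t)>q>\h(B\cap\{u>t\})$ with $q$ rational, then $t$ is the largest number at which $a$ exceeds $q$. So this happens for at most countably many $t$, and the same is true with $\{u<t\}$ in place of $\{u>t\}$. By Lemma~\ref{boxing} we conclude that $a(t)\le CP(U_t,3B)$ for a.e.\ $t$.

Now cover a compact null set $Z\subset S$ by balls $B$ of radius $1/j$, centred in $Z$, such that the balls $3B$ have bounded overlap. Summing and letting $j\to\infty$, we get $\h(Z\cap\{f=t\})\le CP(U_t,Z)$ for a.e.\ $t$. The integral of the right side in $t$ is $C\int_Z|\nabla u|\,d\mu=0$.

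Conversely, assume (i), (ii) and (iii). We may suppose that $\h(S)>0$. Consider first the case $0\le f\le1$, and let $\ep>0$. Any set $W$ with $\h(W)<\eta$ admits a function $\zeta\in L^{1,1}$ with
\[
0\le\zeta\le1,\qquad\zeta=1\text{ on }W,\qquad\h(\{\zeta>0\})+\|\nabla\zeta\|_1\le C\eta,
\]
namely the supremum of the cutoffs of a suitable cover.

Put $\zeta_0=g_0=1$. For $k\ge1$ choose an open set $W_k$ such that the restrictions of $f$ and $\zeta_{k-1}$ to $S\setminus W_k$ are continuous. Let $\zeta_k$ be the function associated with $W_k$, and set $g_k=g_{k-1}(2\zeta_k-1)_+$. Then
\[
\|\nabla g_k\|_1\le2\|\nabla\zeta_k\|_1+\int_{\{\zeta_k>0\}}|\nabla g_{k-1}|\,d\mu.
\]
Sets of small content have small measure. So by taking the content of $W_k$ small enough we achieve that $\|\nabla g_k\|_1\le2^{-k}\ep$ and $\h(\{\zeta_k>0\})\le2^{-k}$. By Lemma~\ref{small} we can also achieve that $m(K)\le2^{-k}\ep$ for all tame $K\subset\{\zeta_k>0\}$.

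The sets $K_k=(S\setminus W_{k+1})\cap\{\zeta_k\ge1/2\}$, $k\ge0$, are tame, and $g_k-g_{k+1}$ vanishes on $S\setminus K_k$. Let $w_k$ be given by Lemma~\ref{extend} for $K_k$ and $2^{-k}\ep$, and consider
\[
u=\sum_{k\ge0}(g_k-g_{k+1})w_k.
\]
By \eqref{mK} and the choices above, the $L^1$-norms of the gradients of the terms add up to at most $CV(f)+C\ep$. On $S$ the partial sums equal $(1-g_k)f$, and these converge to $f$ outside $\bigcap_k\{\zeta_k>0\}$, a set of zero content. By (F3), $u$ is an extension of $f$ with $\|\nabla u\|_1\le CV(f)+C\ep$.

For general $f$ let $f_j=\min\{1,(f-j)_+\}$, $j\in\Z$. These functions satisfy (i), (ii) and (iii), and $\sum_jV(f_j)\le V(f)$. Since
\[
f=\sum_{j\ge0}f_j+\sum_{j<0}(f_j-1),
\]
we extend each $f_j$, with $2^{-|j|}\ep$ in place of $\ep$, and apply (F3) again. As $\ep$ was arbitrary, the proof is complete.
\end{proof}

\end{document}
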